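\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xn}{X^{(n)}}
\newcommand{\fh}{\widehat f_n}

\begin{document}
\title{\bf Frequentist coverage of adaptive credible sets for Dirichlet process mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article studies whether the credible sets of a Dirichlet process mixture are confidence sets for the sampling density. We prove an anti-concentration inequality for the posterior distribution that holds for every kernel and requires no identifiability of the mixing measure. Under a polished tail type condition on the truth, it implies that a Hellinger credible ball, enlarged by a multiple of $\sqrt{\log n}$, has frequentist coverage tending to one. An example shows that this factor cannot be reduced in general. We apply the theory to the usual location mixture of normals in dimension $d$. The enlarged credible balls are honest and adaptive over a scale of self-similar densities of unknown smoothness $\beta$. As a by-product, the posterior contraction rate on these classes is shown to be exactly $\{(\log n)^{1+d/2}/n\}^{\beta/(2\beta+d)}$.
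\end{abstract}

\section{Introduction}
Dirichlet process mixtures \cite{Fer,Lo,EW} are the standard Bayesian tool for density estimation. Much of their appeal is that the posterior distribution supplies a measure of uncertainty together with the estimate. In infinite dimensions, however, a set of posterior probability $0.95$ can miss the truth with probability tending to one \cite{Cox,Fre}. This raises the question whether a credible ball computed from a Dirichlet process mixture contains the true density, when the smoothness of that density is unknown.

On the frequentist side, the limits of such a statement are well understood. Confidence sets cannot be both honest and adaptive over a wide range of smoothness levels \cite{Low,RV}. They can be once attention is restricted to self-similar densities \cite{GN}, whose roughness is visible at every scale.

On the Bayesian side, the theory of mixtures has concentrated on rates of contraction. For location mixtures of normals, rates that are minimax up to logarithmic factors were obtained in \cite{GV07,KRV,STG}. Location-scale mixtures are treated in \cite{CD}, and recent results on the mixing measure include \cite{Asc,BLRH}. Coverage is understood for other priors. For Gaussian priors in the white noise model, \cite{SVZ} proved that enlarged credible balls are honest under a polished tail condition; see also \cite{Bel,Ray,HS}. The work closest to ours is that of Rousseau and Szab\'o \cite{RS}. They proved coverage for sieve priors after an enlargement of order $\sqrt{\log n}$, by showing that a small ball around a data-dependent center has little posterior mass.

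These arguments use either conjugacy or a local comparison between the statistical distance and a Euclidean distance on the parameters. A mixture offers neither: components can merge or vanish, and the Fisher information can be arbitrarily close to singular. Moreover, the usual prior mass bounds for $k$ components are accurate only to a factor $e^{Ck\log n}$, which costs a power of $n$ in the radius. We know of no earlier adaptive coverage theorem for the credible balls of a Dirichlet process mixture.

The aim of this paper is to prove one. We start from an idea of Yang and Pati \cite{YP}, who obtained model selection consistency without evaluating marginal likelihoods. They paired a lower bound on local prior mass with an \emph{anti-concentration} bound, and derived the latter from the eigenvalues of a covariance kernel by a volume argument. We use the same pairing to bound the spread of the posterior from below. The eigenvalues are now those of the information matrix of the mixture weights. They cannot be computed, but we show that many of them must be large unless the mixture can be compressed to few components. The volume argument is then run inside small boxes of weights, where the posterior is compared with itself, so that no prior mass has to be known accurately.

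In \S\ref{s:back} we formulate the problem and recall the contraction theory. The anti-concentration inequality is given in \S\ref{s:anti}, the coverage theorem in \S\ref{s:cov}, and the application to normal mixtures in \S\ref{s:normal}. Proofs are collected in \S\ref{s:proofs} and the Appendix.

\subsection{Notations}
Densities are taken with respect to a $\sigma$-finite measure, which is omitted from integrals. For nonnegative integrable functions, $h(f,p)=\|\sqrt f-\sqrt p\|_2$. For densities, $h^2(f,p)\le\|f-p\|_1\le2h(f,p)$, and we set
\[
B(f,\eps)=\Big\{p:\ \int f\log(f/p)\le\eps^2,\ \int f\log^2(f/p)\le\eps^2\Big\}.
\]
The $\eps$-covering number of $\mathcal P$ is $N(\eps,\mathcal P,h)$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $y\circ z$ for the coordinatewise product. The $N(0,\Sigma)$ density is $\phi_\Sigma$, and $\phi=\phi_I$. The spectrum of a function is the support of its Fourier transform. The constants $c,C>0$ may change from line to line.

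\section{Background and problem formulation}\label{s:back}
Let $\Xn=(X_1,\dots,X_n)$ be i.i.d.\ with density $f$. Let $\psi_{\eta,\theta}$ be any jointly measurable family of densities, where $\eta$ is a hyperparameter shared by all components, such as a bandwidth. For a fixed $\alpha>0$, the prior $\Pi$ is
\begin{equation}\label{e:prior}
p=\int\psi_{\eta,\theta}\,dG(\theta)=\sum_{i\ge1}w_i\psi_{\eta,\theta_i},\qquad G\mid\eta\sim{\rm DP}(\alpha H_\eta),
\end{equation}
with an arbitrary prior on $\eta$. We regard the weights $w_i$ and the atoms $\theta_i$ as part of the parameter. Let $\mathcal M_k$ be the set of mixtures of at most $k$ kernels with a common $\eta$, and let
\[
b_k(f)=\inf_{q\in\mathcal M_k}h(f,q).
\]

Fix $\gamma\in(0,1)$ and a density estimator $\fh$, for instance the posterior mean. The credible radius and the credible ball enlarged by a factor $L$ are
\[
r_n=\min\{r:\Pi(h(p,\fh)\le r\mid\Xn)\ge1-\gamma\},\qquad
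\mathcal C_n(L)=\{p:h(p,\fh)\le Lr_n\}.
\]

\paragraph{Definition:} The sets $\mathcal C_n(L_n)$ are \emph{honest} over classes $\mathcal F_n$ if
$\inf_{f\in\mathcal F_n}\PP_f(f\in\mathcal C_n(L_n))\to1$.

\subsection{Contraction of posterior distributions}
We recall some standard facts; see \cite{GGV,GV17}. Let
\[
A_n(t)=\Big\{\int\prod_{i=1}^n\frac{p(X_i)}{f(X_i)}\,d\Pi\ge e^{-t}\Big\}.
\]
By Lemma 8.1 of \cite{GGV},
\begin{equation}\label{e:evid}
\Pi(B(f,\eps))\ge e^{-n\eps^2}\quad\Longrightarrow\quad\PP_f\big(A_n(3n\eps^2)^c\big)\le(n\eps^2)^{-1}.
\end{equation}
If an event $E$ involves both the parameter and the sample, Fubini's theorem gives
\begin{equation}\label{e:transfer}
\E_f\big[\Pi(E\mid\Xn)1_{A_n(t)}\big]\le e^t\int\PP_p(E)\,d\Pi .
\end{equation}
This is the inequality behind the lower bounds of \cite{Cas} and the anti-concentration argument of \cite{YP}.

\begin{theorem}[\cite{GGV}, Theorem 2.1 and its proof]\label{t:ggv}
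Suppose that $\Pi(B(f,\eps))\ge e^{-n\eps^2}$, and that a set $\mathcal P$ satisfies $\log N(\eps,\mathcal P,h)\le C_1n\eps^2$ and $\Pi(\mathcal P^c)\le e^{-5n\eps^2}$. There are $M$ and $C$, depending only on $C_1$, such that
$\Pi(h(p,f)>M\eps\mid\Xn)\le e^{-n\eps^2}$ with $\PP_f$-probability at least $1-C/(n\eps^2)$.
\end{theorem}

Let $\mathcal W_N$ be the event that the weights other than the $N$ largest sum to at most $1/n$. In the stick-breaking construction, the mass left after $N$ steps exceeds $1/n$ with probability $\PP\{{\rm Poisson}(\alpha\log n)\ge N\}$. This probability is at most $(e\alpha\log n/N)^N$, and so
\begin{equation}\label{e:stick}
\Pi(\mathcal W_N^c)\le(e\alpha\log n/N)^N.
\end{equation}

\section{Anti-concentration and coverage for Dirichlet process mixtures}
We first bound the spread of the posterior for an arbitrary kernel. We then deduce coverage, and finally verify all the assumptions for normal mixtures.

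\subsection{Posterior anti-concentration}\label{s:anti}
\begin{theorem}[Anti-concentration]\label{t:anti}
There are a universal constant $c>0$ and an integer $n_0=n_0(\alpha)$ with the following property. Let $n\ge n_0$ and $0<\eps\le1$, and let $1\le m\le N$ be integers with $N\log n\le n\eps^2$. Put
\[
\mathcal S=\mathcal W_N\cap\{b_{2m}(p)\ge\eps\},\qquad r^2=c\,\Big(\frac mN\Big)^3\,\frac mn .
\]
Then, for every prior \eqref{e:prior}, every density $f$ and every estimator $\fh$,
\[
\E_f\Pi\big(h(p,\fh)\le r\mid\Xn\big)\le\PP_f\big(A_n(n\eps^2)^c\big)+\E_f\Pi(\mathcal S^c\mid\Xn)+2e^{-m}+\frac2{nr^2}.
\]
\end{theorem}

\noindent On $\mathcal S$, a posterior draw has essentially $N$ components and cannot be reduced to $2m$. When $m$ and $N$ are comparable, the posterior is therefore spread over a distance of order at least $\sqrt{m/n}$, as in a regular model with $m$ parameters. The theorem makes no smoothness, identifiability or tail assumption on the kernel.

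\subsection{Coverage of credible balls}\label{s:cov}
Let $\mathcal F_n$ be classes of densities, and attach to each $f\in\mathcal F_n$ a rate $\eps_n=\eps_n(f)$. The constants $\nu\in(0,1)$ and $M\ge4/\sqrt\nu$ and the numbers $\rho_n\in[n^{-\nu/5},1]$ below do not depend on $f$.

\paragraph{Assumption A1 (Prior concentration):} $n\eps_n^2\ge n^\nu$ and $\Pi(B(f,\eps_n))\ge e^{-n\eps_n^2}$.

\paragraph{Assumption A2 (Contraction):} $\sup_{f\in\mathcal F_n}\E_f\Pi(h(p,f)>M\eps_n\mid\Xn)\to0$.

\medskip\noindent In the language of \cite{YP}, A1 bounds the local Bayesian complexity by $\eps_n^2$. Assumption A2 usually follows from Theorem~\ref{t:ggv}.

\paragraph{Assumption A3 (Polished tail):} $b_k(f)\ge2M\eps_n$ for $1\le k\le\rho_n\,n\eps_n^2/\log n$.

\medskip\noindent The main case is that of constant $\rho_n$, which is the analogue for mixtures of the conditions in \cite{SVZ,RS}. Indeed, suppose that $b_{Rk}(f)\le b_k(f)/2$ for an integer $R$ and all $k\ge k_0$. Suppose also that $\eps_n$ is of oracle order, $\eps_n^2\le C\min_k\{b_k^2(f)+k\log n/n\}$. Then $b_k^2(f)\ge\eps_n^2/(2C)$ at $k=\lfloor n\eps_n^2/(2C\log n)\rfloor$. Dividing $k$ by a fixed power of $R$ gives A3 with constant $\rho_n$.

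\begin{theorem}[Coverage]\label{t:cov}
Suppose A1--A3 hold for all large $n$. There are $c,L>0$, depending only on $M$, such that for every estimator $\fh$,
\[
\inf_{f\in\mathcal F_n}\PP_f\Big(\frac{c\,\rho_n^2\,\eps_n}{\sqrt{\log n}}\le r_n\le M\eps_n+h(\fh,f)\Big)\to1,
\]
and the sets $\mathcal C_n(L\rho_n^{-2}\sqrt{\log n})$ are honest over $\mathcal F_n$.
\end{theorem}

\noindent For constant $\rho_n$ the enlargement has the same order as in \cite{RS}, so the singular geometry of mixtures costs nothing. This order is the best possible under our assumptions.

\begin{proposition}[Sharpness]\label{p:sharp}
There are a prior of the form \eqref{e:prior} and densities $f_n$ such that $\mathcal F_n=\{f_n\}$ satisfies A1--A3 with constant $\rho_n$, and the following holds. If $\fh$ is the posterior mean and $L_n=o(\sqrt{\log n})$, then $\PP_{f_n}(f_n\in\mathcal C_n(L_n))\to0$.
\end{proposition}

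\subsection{Application to density estimation with normal mixtures}\label{s:normal}
Take $p=\phi_\Sigma*G$ on $\R^d$, where $G\sim{\rm DP}(\alpha H)$ and $H$ is a nondegenerate normal distribution. Independently, let $\Sigma$ be inverse Wishart if $d\ge2$, and let $\Sigma^{-1/2}$ be gamma distributed if $d=1$. These are standard specifications for which \cite{STG} obtained adaptive rates. We consider the following conditions, with $\beta>0$ and $A\ge1$.

\paragraph{Assumption NM1 (Smoothness):} $f=\phi g$, where $g\ge1/A$ and $g=\sum_{j\ge0}g_j$. Each $g_j$ is real, has spectrum in $\{|\xi|\le2^j\}$, and satisfies $\|g_j\|_\infty\le A2^{-j\beta}$.

\paragraph{Assumption NM2 (Self-similarity):} For every $\omega\ge A$, every unit vector $v$, and every integrable $u$ with spectrum in $\{|\xi\cdot v|\le\omega\}$, we have $\|f-u\|_1\ge\omega^{-\beta}/A$.

\medskip\noindent The decomposition in NM1 is the Littlewood--Paley description of the H\"older--Zygmund space, and it exists for every $g$ of finite $\beta$-H\"older norm. Assumption NM2 is an $L_1$ version of the condition in \cite{GN}. It says that $f$ is no smoother than $\beta$ in any direction. Let $\mathcal F(\beta,A)$ be the class of densities satisfying both. An example, for small $c$ and large $A$, is $g\propto1+c\sum_{j\ge0}\sum_{l=1}^d2^{-j\beta}\cos(2^jx_l)$. Here NM2 follows by evaluating Fourier transforms at the points $2^j$ on the coordinate axes. Put
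\[
\eps_{n,\beta}=\Big\{\frac{(\log n)^{1+d/2}}n\Big\}^{\beta/(2\beta+d)}.
\]

\begin{theorem}[Honest and adaptive credible balls]\label{t:normal}
Fix $0<\beta_1\le\beta_2<\infty$ and $A\ge1$. There are $c,C,L>0$ such that, uniformly over $\beta\in[\beta_1,\beta_2]$ and $f\in\mathcal F(\beta,A)$:
\begin{enumerate}
\item for any estimator $\fh$, $\ \PP_f\big(f\in\mathcal C_n(L\sqrt{\log n})\big)\to1$;
\item if $\fh$ is the posterior mean, $\ \PP_f\big(c\,\eps_{n,\beta}/\sqrt{\log n}\le r_n\le C\eps_{n,\beta}\big)\to1$;
\item $\E_f\Pi\big(c\,\eps_{n,\beta}\le h(p,f)\le C\eps_{n,\beta}\mid\Xn\big)\to1$.
\end{enumerate}
\end{theorem}

\noindent The prior does not involve $\beta$, yet the confidence set has radius $n^{-\beta/(2\beta+d)}$ up to a logarithmic factor. Any enlargement $L_n$ with $L_n/\sqrt{\log n}\to\infty$ works for all $\beta_1,\beta_2,A$ at once. Part 3 shows that a logarithmic loss in the rates of \cite{KRV,STG} is a real feature of this prior, and identifies its power on these classes. Other tails can be handled with a larger enlargement.

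\begin{corollary}\label{c:stg}
Let $f$ be a bounded density satisfying NM2, with $\|f(\cdot-x)-f\|_1\le C|x|^{\beta_0}$ for some $\beta_0>0$. Let $\ell$ be the largest integer smaller than $\beta$. Assume the conditions of \cite{STG}: for a function $F_0$ and positive constants $\tau_0,\tau_1,\delta$,
\begin{itemize}
\item $|D^kf(x+y)-D^kf(x)|\le F_0(x)e^{\tau_0|y|^2}|y|^{\beta-\ell}$ for derivatives of order $|k|=\ell$;
\item $(F_0/f)^{(2\beta+\delta)/\beta}$ and $(|D^kf|/f)^{(2\beta+\delta)/|k|}$, $1\le|k|\le\ell$, are integrable under $f$;
\item $f(x)\le Ce^{-c|x|^{\tau_1}}$.
\end{itemize}
Then $\PP_f\big(f\in\mathcal C_n(L(\log n)^{1/2+2d(1+1/\tau_1+1/\beta)})\big)\to1$ for a sufficiently large $L$.
\end{corollary}

\noindent Proposition~\ref{p:sharp} uses a discrete kernel. We have not proved that the full factor $\sqrt{\log n}$ is necessary for the normal kernel.

\section{Proofs}\label{s:proofs}
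\subsection{Proof of Theorem~\ref{t:anti}}
We begin with the eigenvalue bound. Let $\psi_1,\dots,\psi_K$ be kernels with a common $\eta$, and let $\lambda_0\ge0$ have integral $R\in(0,\infty)$. For $y\in[0,\infty)^K$ put $\lambda_y=\lambda_0+\sum_iy_i\psi_i$. For a fixed $y$ with positive coordinates, define
\begin{equation}\label{e:F}
u=\Big(\frac{y_i\psi_i}{\lambda_y}\Big)_{i\le K},\qquad F=\int uu^{\top}\lambda_y ,
\end{equation}
with $u=0$ where $\lambda_y=0$. Then $|u|\le1$ pointwise, and $\lambda_{y\circ z}-\lambda_{y\circ z'}=\lambda_y\,(z-z')\cdot u$. Let $e_1\ge\dots\ge e_K$ be the eigenvalues of $F$, with orthonormal eigenvectors $v_1,\dots,v_K$ chosen measurably.

\begin{lemma}[Compression]\label{l:compress}
Let $z\in[1,2]^K$, $S=\int\lambda_{y\circ z}$ and $p=\lambda_{y\circ z}/S$. If $K<m$, then $\sqrt S\,b_{2m}(p)\le2\sqrt R$. If $K\ge m$, then
\[
\sqrt S\,b_{2m}(p)\le2\sqrt R+6K\sqrt{e_m/m}.
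\]
\end{lemma}

\begin{proof}
Nonzero vectors in a normed space satisfy $\big\|a/\|a\|-a'/\|a'\|\big\|\le2\|a-a'\|/\|a\|$. Also, deleting $\lambda_0$ from $\lambda_{y\circ z'}$ moves it by at most $\sqrt R$ in the distance $h$. Hence, for every nonzero $z'\ge0$ with at most $2m$ nonzero coordinates,
\[
\sqrt S\,b_{2m}(p)\le2\sqrt R+2h(\lambda_{y\circ z},\lambda_{y\circ z'}).
\]
If $1\le K<m$, take $z'=z$. If $K=0$, then $R=S$ and the claim is trivial.

Let $K\ge m$. Consider the polytope of all $z'\in[0,2K/m]^K$ such that $\sum z_i'=\sum z_i$ and $v_j\cdot z'=v_j\cdot z$ for $j<m$. It contains $z$; let $z'$ be one of its vertices. There are $m$ equations, so at most $m$ coordinates of $z'$ lie strictly between $0$ and $2K/m$. Since $\sum z'_i\le2K$, at most $m$ coordinates equal $2K/m$. Thus $z'$ has at most $2m$ nonzero coordinates. Furthermore $|z-z'|^2\le|z|^2+|z'|^2\le8K^2/m$. Using $\lambda_{y\circ z}\ge\lambda_y$ and the orthogonality of $z-z'$ to $v_1,\dots,v_{m-1}$,
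\[
h^2(\lambda_{y\circ z},\lambda_{y\circ z'})\le\int\frac{(\lambda_{y\circ z}-\lambda_{y\circ z'})^2}{\lambda_y}=(z-z')^\top F(z-z')\le\frac{8e_mK^2}m.\qedhere
\]
\end{proof}

We now prove the theorem. Take $n_0$ so large that $\log n\ge96$ and $n\ge\alpha+\alpha^2$. Take $c\le1/16$, so that $r\le1/4$. Set
\[
\tau=\frac{m\,n\eps^2}{2592N^2},\qquad\kappa=\frac m{6N},\qquad s^2=10^{-6}\Big(\frac mN\Big)^3 .
\]
It suffices to work on the event $A_n(n\eps^2)$.

\paragraph{Step 1 (Unnormalized weights):} Write $w_i=J_i/S$, where the $J_i$ are the points of a Poisson process of intensity $\alpha t^{-1}e^{-t}\,dt$ and $S=\sum J_i$. The sum $S$ is Gamma$(\alpha)$ and is independent of the normalized weights \cite{Fer,GV17}. Put $\lambda=Sp$. Given the data, let $Q$ be the probability measure proportional to $\prod_t\lambda(X_t)=S^n\prod_tp(X_t)$ times the prior. Under $Q$, the parameter has its posterior distribution and $S$ is an independent Gamma$(n+\alpha)$ variable. Since $(\sqrt S-\sqrt n)^2\le(S-n)^2/n$, the event $\mathcal V=\{|\sqrt S-\sqrt n|\le r\sqrt n\}$ satisfies
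\begin{equation}\label{e:V}
Q(\mathcal V^c)\le2/(nr^2).
\end{equation}
On $\mathcal V$ we have $n/2\le S\le2n$.

Let $K$ be the number of jumps larger than one. List them in random order as $1+x_1,\dots,1+x_K$, with kernels $\psi_1,\dots,\psi_K$. Put $\lambda_0=\sum_i\min(J_i,1)\psi_{\eta,\theta_i}$, so that $\lambda=\lambda_x$ and $K\le R$. Let $\mathcal Z$ consist of $\eta$, $K$, the atoms of the large jumps, and the small jumps with their atoms. It determines $\lambda_0$. Under the prior, the $x_i$ are i.i.d.\ given $\mathcal Z$, with density proportional to $e^{-x_i}/(1+x_i)$. Under $Q$, their conditional density on $(0,\infty)^K$ is therefore
\begin{equation}\label{e:pi}
\pi(x)\propto\prod_{t=1}^n\lambda_x(X_t)\prod_{i=1}^K\frac{e^{-x_i}}{1+x_i}.
\end{equation}
It is smooth and positive, because $\lambda_0(X_t)>0$ for all $t$, $Q$-almost surely.

Finally, enlarge the space with independent variables $\zeta_i$ of density $1/(\zeta\log2)$ on $[1,2]$, and put $y_i=x_i/\zeta_i$. Given $\mathcal Z$, the pair $(x,y)$ has density
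\begin{equation}\label{e:joint}
\pi(x)\prod_{i=1}^K\frac{1\{y_i\le x_i\le2y_i\}}{y_i\log2}.
\end{equation}
Define $u$, $F$, $e_j$ and $v_j$ by \eqref{e:F} at this $y$. They depend only on $(\mathcal Z,y)$.

\paragraph{Step 2 (Expected and observed information):} On $\mathcal S\cap\mathcal V$,
\[
K\le R\le N+S/n\le3N\le n\eps^2/32,\qquad \sqrt S\,b_{2m}(p)\ge\sqrt{n\eps^2/2}.
\]
Lemma~\ref{l:compress} with $z=\zeta$ then gives $K\ge m$ and $e_m\ge mn\eps^2/(288K^2)\ge\tau$.

Whenever $K\ge m$ and $e_m\ge\tau$, define a function on the sample space by
\[
T=\sum_{j\le m}\frac{(v_j\cdot u)^2}{e_j}.\qquad\text{Then}\quad0\le T\le\frac1\tau,\qquad\int T\lambda_y=m .
\]
Let $E$ be the event that $\mathcal V$ holds, $K\ge m$, $e_m\ge\tau$, and $\sum_tT(X_t)>7m+2n\eps^2/\tau$. On $\mathcal V$ we have $p\le4\lambda_y/n$, so $n\int Tp\le4m$. Since $e^{\tau T}\le1+(e-1)\tau T$, Markov's inequality gives, for every fixed value of the parameter and the auxiliary variables,
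\[
\PP_p(E)\le\exp\{4(e-1)m\tau-7m\tau-2n\eps^2\}\le e^{-2n\eps^2}.
\]
The measure $Q$ is the posterior for the prior $\Pi$ extended by an independent $S\sim$ Gamma$(n+\alpha)$, the random order and $\zeta$. So \eqref{e:transfer} applies and yields
\begin{equation}\label{e:E}
\E_f\big[Q(E)1_{A_n(n\eps^2)}\big]\le e^{-n\eps^2}\le e^{-m}.
\end{equation}
We have shown that $\mathcal S\cap\mathcal V\cap E^c$ is contained in
\[
\mathcal T=\Big\{m\le K\le3N,\quad e_m\ge\tau,\quad\sum_tT(X_t)\le7m+2n\eps^2/\tau\Big\}.
\]
Given the data, $\mathcal T$ depends only on $(\mathcal Z,y)$.

\paragraph{Step 3 (Volume bound in one box):} On $\mathcal V$, the inequality $h(p,\fh)\le r$ implies that $x$ belongs to
\[
\mathcal B=\{x:h(\lambda_x,n\fh)\le2r\sqrt n\}.
\]
Fix $(\mathcal Z,y)$ in $\mathcal T$. Put $\Psi(z)=\log\pi(y\circ z)$ and $\mathcal B_y=\{z\in[1,2]^K:y\circ z\in\mathcal B\}$. For a standard normal vector $\xi\in\R^m$, let
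\[
Z=s\sum_{j\le m}\xi_jv_j/\sqrt{e_j}.
\]
Each coordinate of $Z$ has variance at most $s^2/\tau$. Our constants satisfy $\kappa^2\tau/(2s^2)\ge\log n\ge\log(4K)$, so $\|Z\|_\infty\le\kappa$ with probability at least $1/2$. Let $\PP^*$ and $\E^*$ refer to the law of $Z$ conditioned on this event. This law is symmetric, and $\E^*(Z\cdot u)^2\le2s^2T$.

The last product in \eqref{e:pi} is log-convex, and $\lambda_{y\circ z}\ge\lambda_y/2$ when all $z_i\ge1/2$. Hence, for $z\in[1,2]^K$ and $\|Z\|_\infty\le\kappa$, Taylor's formula gives
\[
\Psi(z+Z)\ge\Psi(z)+\nabla\Psi(z)\cdot Z-2\sum_t\{Z\cdot u(X_t)\}^2 .
\]
The linear term has mean zero under $\PP^*$, and $4s^2\sum_tT(X_t)\le m$ on $\mathcal T$. By Jensen's inequality, $e^{\Psi(z)}\le e^m\,\E^*e^{\Psi(z+Z)}$. Integrating over $\mathcal B_y$,
\begin{equation}\label{e:smooth}
\int_{\mathcal B_y}e^{\Psi(z)}dz\le e^m\int_{[1-\kappa,2+\kappa]^K}e^{\Psi(z)}\,\PP^*(z-Z\in\mathcal B_y)\,dz .
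\end{equation}
For $z',z''\in\mathcal B_y$, both $\lambda_{y\circ z'}$ and $\lambda_{y\circ z''}$ are at most $2\lambda_y$. Therefore
\[
(z'-z'')^\top F(z'-z'')\le8h^2(\lambda_{y\circ z'},\lambda_{y\circ z''})\le128nr^2 .
\]
It follows that the set of $\xi$ with $z-Z\in\mathcal B_y$ has squared diameter at most $128nr^2/s^2=128\cdot10^6cm$. A ball of radius $\varrho$ in $\R^m$ has volume at most $(2\pi e\varrho^2/m)^{m/2}$, and hence standard normal measure at most $(e\varrho^2/m)^{m/2}$. So the probability in \eqref{e:smooth} is at most $2(128\cdot10^6ec)^{m/2}$. This is at most $e^{-4m}$ for a small universal $c$. In the variable $x$, we obtain
\begin{equation}\label{e:box}
\int_{\mathcal B}\pi(x)1\{y\le x\le2y\}\,dx\le e^{-3m}\int\pi(x)1\{(1-\kappa)y\le x\le(2+\kappa)y\}\,dx .
\end{equation}

\paragraph{Step 4 (Averaging over boxes):} Integrate \eqref{e:box} over $y$ in $\mathcal T$ against $\prod_idy_i/(y_i\log2)$. On the right, extend the integral to all $y$. By \eqref{e:joint} and Fubini's theorem,
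\[
Q(x\in\mathcal B,\ \mathcal T\mid\mathcal Z)\le e^{-3m}\Big\{\frac1{\log2}\log\frac{2+\kappa}{1-\kappa}\Big\}^{3N}\le e^{-3m}(1+4\kappa)^{3N}\le e^{-m}.
\]
Finally,
\[
Q(h(p,\fh)\le r)\le Q(\mathcal S^c)+Q(\mathcal V^c)+Q(E)+Q(x\in\mathcal B,\ \mathcal T).
\]
Together with \eqref{e:V} and \eqref{e:E}, this proves the theorem.\qed

\subsection{Proof of Theorem~\ref{t:cov}}
All limits below are uniform over $\mathcal F_n$. Apply Theorem~\ref{t:anti} with
\[
\eps=M\eps_n,\qquad N=\Big\lfloor\frac{n\eps^2}{\log n}\Big\rfloor,\qquad m=\Big\lfloor\frac{\rho_nn\eps_n^2}{2\log n}\Big\rfloor .
\]
We have $\eps\le1$ by A3, since $b_k\le\sqrt2$. Also $m\to\infty$ and $r\ge c\rho_n^2\eps_n/\sqrt{\log n}$ with $c=c(M)$. In particular $nr^2\ge c^2n^{\nu/5}/\log n\to\infty$.

By A1 and \eqref{e:evid}, the event $A_n(3n\eps_n^2)\subset A_n(n\eps^2)$ has probability tending to one. For large $n$, \eqref{e:stick} gives
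\[
\Pi(\mathcal W_N^c)\le e^{-\nu N(\log n)/2}\le e^{-\nu M^2n\eps_n^2/3}\le e^{-5n\eps_n^2}.
\]
Hence, by \eqref{e:transfer},
\begin{equation}\label{e:W}
\E_f\Pi(\mathcal W_N^c\mid\Xn)\to0 .
\end{equation}
If $h(p,f)\le\eps$, then $b_{2m}(p)\ge b_{2m}(f)-\eps\ge\eps$ by A3. So A2 gives $\E_f\Pi(\mathcal S^c\mid\Xn)\to0$. Theorem~\ref{t:anti} and Markov's inequality now show that $r_n\ge r$ with probability tending to one.

By A2, with probability tending to one the set $\{h(p,f)\le M\eps_n\}$ has posterior mass larger than $\max(\gamma,1-\gamma)$. This gives the upper bound on $r_n$. It also forces that set to meet $\mathcal C_n(1)$, so that
\[
h(\fh,f)\le r_n+M\eps_n\le\big(1+Mc^{-1}\rho_n^{-2}\sqrt{\log n}\big)r_n .
\]
Take $L=1+M/c$.\qed

\subsection{Proof of Proposition~\ref{p:sharp}}
The sample space is $\{1,2,\dots\}\times\{+,-\}$. For each $j$ there are two kernels. One is uniform on $\{(j,+),(j,-)\}$ and has $\alpha H$-mass $j^{-2}$. The other is the point mass at $(j,+)$ and has $\alpha H$-mass $j^{-80}$. Then $p(j,\pm)=W_j(1\pm t_j)/2$, where $W$ is Dirichlet with parameters $\alpha_j=j^{-2}+j^{-80}$, and the $t_j\sim{\rm Beta}(j^{-80},j^{-2})$ are independent of each other and of $W$.

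Let $k=\lfloor\sqrt n\rfloor$, $I=\{k+1,\dots,2k\}$ and $\delta^2=k\log n/n$. Put $f_n(j,\pm)=(1\pm\delta)/(2k)$ for $j\in I$, and let $u_n$ be uniform on the same $2k$ points. Then $\delta/2\le h(f_n,u_n)\le\delta$. By Markov's inequality, $\Pi(t_j>1/n)\le n^{-38}$ for $j\in I$.

Let $n_{j\pm}$ be the counts and $n_j=n_{j+}+n_{j-}$. Under the posterior, $W$ is Dirichlet$(\alpha_j+n_j)$, and each $t_j$ is updated independently by the likelihood $(1+t)^{n_{j+}}(1-t)^{n_{j-}}$. This likelihood is at least $1/4$ for $t\le1/n$. It never exceeds $\exp\{(n_{j+}-n_{j-})^2/n_j\}$, because the Kullback--Leibler divergence is bounded by the $\chi^2$ divergence. By Bernstein's inequality, with probability tending to one,
\[
n_j\ge n/(2k),\qquad|n_{j+}-n_{j-}|\le4\sqrt{n\log n/k}\qquad\text{for all }j\in I .
\]
On this event the likelihood is at most $n^{32}$, so $\Pi(t_j>1/n\mid\Xn)\le8n^{-6}$ for $j\in I$. Next,
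\[
h^2(p,u_n)\le2k\sum_{j\in I}(W_j-1/k)^2+2\sum_{j\notin I}W_j+2\max_{j\in I}t_j^2 .
\]
By the Dirichlet and binomial moment formulas, the first two terms have expectation $O(k/n)$. Hence
\begin{equation}\label{e:toy}
\int h^2(p,u_n)\,d\Pi(p\mid\Xn)=O_\PP(k/n).
\end{equation}
Convexity of $h^2$ and Markov's inequality show that $h(\fh,u_n)$ and $r_n$ are both $O_\PP(\delta/\sqrt{\log n})$. Since $h(f_n,u_n)\ge\delta/2$, the coverage tends to zero when $L_n=o(\sqrt{\log n})$.

It remains to check the assumptions, with $\eps_n=C\delta$, $\nu=1/2$ and $M=6$. Consider the event that $t_j\le1/n$ and $1-1/n\le kW_j\le1-1/(2n)$ for all $j\in I$. On it, $p/f_n=1+O(\delta)$ on the support of $f_n$, and $p$ has mass at most $1/n$ elsewhere. Thus $p\in B(f_n,C\delta)$. Since $1/\Gamma(\alpha_j)\ge\alpha_j\ge(2k)^{-2}$ for $j\in I$, the Dirichlet density gives this event prior probability $e^{-O(k\log n)}$. So A1 holds for large $C$. Assumption A2 follows from \eqref{e:toy}. A mixture of at most $k/2$ kernels misses half of the support of $f_n$, and is at squared distance at least $1/2$ from it. This is A3 with $\rho_n=1/(2C^2)$.\qed

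\subsection{Proof of Theorem~\ref{t:normal}}
From now on constants may depend on $d,A,\beta_1,\beta_2$ and the prior. Put $\beta_0=\min(\beta_1,1/2)$. Under NM1, Bernstein's inequality for band-limited functions gives $|g_j(x)-g_j(x')|\le C2^{-j\beta}\min(1,2^j|x-x'|)$. So $g$ and its partial sums are uniformly bounded and uniformly $\beta_0$-H\"older. Consequently,
\begin{equation}\label{e:mod}
\|f\|_\infty\le C,\qquad\|f(\cdot-x)-f\|_1\le C|x|^{\beta_0}.
\end{equation}
We use two lemmas, proved in the Appendix. Their logarithmic factors match, which is what allows a constant $\rho_n$.

\begin{lemma}\label{l:mass}
Under NM1, $\Pi(B(f,C\omega^{-\beta}))\ge\exp\{-C\omega^d(\log\omega)^{1+d/2}\}$ for all $\omega\ge C$.
\end{lemma}

\begin{lemma}\label{l:atoms}
Assume NM2 and \eqref{e:mod}. If $q\in\mathcal M_k$ and $\|f-q\|_1\le\delta\le c$, then $k\ge c\delta^{-d/\beta}$. If also $f\ge\phi/A$, then $k\ge c\delta^{-d/\beta}\{\log(1/\delta)\}^{d/2}$.
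\end{lemma}

Let $\omega_n=\eps_{n,\beta}^{-1/\beta}$, so that $n\eps_{n,\beta}^2=\omega_n^d(\log n)^{1+d/2}$. By Lemma~\ref{l:mass}, A1 holds with $\eps_n$ a large multiple of $\eps_{n,\beta}$ and $\nu=d/(2\beta_2+d)$.

For A2 we use a stick-breaking sieve as in \cite{STG}. Let $N'=\lceil C'n\eps_n^2/\log n\rceil$. Let $\mathcal P$ consist of the mixtures with
\[
\sum_{i>N'}w_i\le\frac1n,\qquad\max_{i\le N'}|\theta_i|\le n,\qquad\|\Sigma^{-1}\|\le n^2,\qquad\|\Sigma\|\le e^{C'n\eps_n^2}.
\]
Our priors satisfy $\Pi(\|\Sigma^{-1}\|>t)\le Ce^{-c\sqrt t}$ and $\Pi(\|\Sigma\|>t)\le Ct^{-c}$. With the Poisson bound preceding \eqref{e:stick}, this gives $\Pi(\mathcal P^c)\le e^{-5n\eps_n^2}$ for large $C'$. For such covariance matrices,
\[
\|\phi_\Sigma(\cdot-\theta)-\phi_{\Sigma'}(\cdot-\theta')\|_1\le C\big(n|\theta-\theta'|+n^2\|\Sigma-\Sigma'\|\big).
\]
Take nets of mesh $n^{-3}$ for $\Sigma$ and for each of the first $N'$ weights and atoms. They give an $L_1$-net of $\mathcal P$ of radius $C/n$ and log-cardinality at most $Cn\eps_n^2$. Theorem~\ref{t:ggv} now gives A2, and we may enlarge $M$ so that $M\ge4/\sqrt\nu$.

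By Lemma~\ref{l:atoms} with $\delta=4M\eps_n$, the inequality $b_k(f)<2M\eps_n$ forces $k\ge c\omega_n^d(\log n)^{d/2}\ge c'n\eps_n^2/\log n$. This is A3 with constant $\rho_n$. Theorem~\ref{t:cov} gives part 1 and the lower bound in part 2. For the posterior mean, convexity and Theorem~\ref{t:ggv} give $h^2(\fh,f)\le M^2\eps_n^2+2e^{-n\eps_n^2}$ with probability tending to one. This completes part 2.

The upper bound in part 3 is A2. By \eqref{e:W}, the posterior concentrates on densities within $L_1$-distance $2/n$ of $\mathcal M_N$, where $N\le C\omega_n^d(\log n)^{d/2}$. Suppose such a density has $h(p,f)<a\eps_{n,\beta}$ with $0<a<1/3$. For large $n$, Lemma~\ref{l:atoms} with $\delta=3a\eps_{n,\beta}$ gives $N\ge c(3a)^{-d/\beta_2}\omega_n^d(\log n)^{d/2}$. This is impossible if $a$ is a small enough constant.\qed

\subsection{Proof of Corollary~\ref{c:stg}}
Here constants may depend on $f$. We may decrease $\beta_0$ so that $\beta_0\le\min(\beta,1/2)$, which is all that the proof of Lemma~\ref{l:atoms} requires of it. Put $a=d(1+1/\tau_1+1/\beta)$. Under the stated conditions, Theorem 4 of \cite{STG} gives A1 with
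\[
\eps_n=Cn^{-\beta/(2\beta+d)}(\log n)^{(a+1)/(2+d/\beta)}.
\]
The sieve above gives A2. The first part of Lemma~\ref{l:atoms} gives A3 with $\rho_n$ a small multiple of $\eps_n^{-d/\beta}\log n/(n\eps_n^2)\asymp(\log n)^{-a}$. Apply Theorem~\ref{t:cov}.\qed

\appendix
\section*{Appendix: Some results on approximation by normal mixtures}
Both lemmas use a band-limited inverse of Gaussian smoothing. Fix a smooth even function $\chi$ that equals one on $\{|\xi|\le3/2\}$ and vanishes outside $\{|\xi|\le2\}$. Let $\Lambda=\Lambda_{\Sigma,\omega}$ have Fourier transform $\chi(\xi/\omega)(e^{\xi^\top\Sigma\xi/2}-1)$. It is real and even, with integral zero. Taking Fourier transforms shows that
\begin{equation}\label{e:deconv}
\phi_\Sigma*(U+\Lambda*U)=U\quad\text{for bounded $U$ with spectrum in }\{|\xi|\le\omega\}.
\end{equation}
Put $t=\omega^2\|\Sigma\|$. After rescaling to $\omega=1$, the derivatives of $\widehat\Lambda$ of order at most $d+2$ are bounded by $C(1+t)^{d+2}e^{2t}\le Ce^{3t}$. The rescaled function is thus bounded by $Ce^{3t}(1+|x|)^{-d-2}$, and so
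\begin{equation}\label{e:Lambda}
\|\Lambda\|_1\le Ce^{3t},\qquad\int|x|^{\beta_0}|\Lambda(x)|\,dx\le Ce^{3t}\omega^{-\beta_0}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:mass}]
\emph{A continuous mixture.} Let $g^\omega=\sum_{2^j\le\omega}g_j$, so that $\|g-g^\omega\|_\infty\le C\omega^{-\beta}$. Put
\[
s^2=\frac{\beta_0\log\omega}{6\omega^2},\qquad u=g^\omega+\Lambda_{s^2I,\omega}*g^\omega .
\]
By \eqref{e:deconv}, $\phi_{s^2I}*u=g^\omega$. By \eqref{e:Lambda} and the H\"older continuity of $g^\omega$, $\|u-g^\omega\|_\infty\le C\omega^{-\beta_0/2}$. Hence $1/(2A)\le u\le C$ for large $\omega$.

\emph{Discretization.} The function $u$ has spectrum in $\{|\xi|\le\omega\}$, so it is entire and $|u(z+iy)|\le Ce^{\omega|y|}$. Fix $x$ and $|\xi|\ge\omega$. Shifting the contour by $s^2(|\xi|-\omega)$ along $\xi$ shows that the Fourier transform of $z\mapsto u(z)\phi_{s^2I}(x-z)$ at $\xi$ has modulus at most $Ce^{-s^2(|\xi|-\omega)^2/2}$. Let $\Delta=2\pi/(C_0\omega)$ with $C_0$ large. Poisson summation gives, uniformly in $x$,
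\[
\Big|\Delta^d\sum_{z\in\Delta\mathbb Z^d}u(z)\phi_{s^2I}(x-z)-g^\omega(x)\Big|\le C\sum_{l\in\mathbb Z^d\setminus\{0\}}\omega^{-\beta_0C_0^2|l|^2/48}\le C\omega^{-\beta_2}.
\]
Let $R_0=C_1\sqrt{\log\omega}$, with $C_1$ so large that
\begin{equation}\label{e:tail}
\omega^4\int_{|x|>R_0}|x|^4f(x)\,dx\le\omega^{-2\beta_2}.
\end{equation}
Keep only the terms with $|z|\le2R_0$. Their number is $N_0\le C\omega^d(\log\omega)^{d/2}$. For $|x|\le R_0$, the discarded terms have $|x-z|\ge|z|/2>R_0$, and their sum is at most $\omega^{-\beta_2}$. Multiply the remaining sum by $\phi(x)$, and use
\[
\phi(x)\phi_{s^2I}(x-z)=\phi_{(1+s^2)I}(z)\,\phi_{\sigma^2I}\Big(x-\frac z{1+s^2}\Big),\qquad\sigma^2=\frac{s^2}{1+s^2}\ge\omega^{-2}.
\]
The result is at most $(1+C\omega^{-\beta})f$ everywhere, and at least $(1-C\omega^{-\beta})f$ on $\{|x|\le R_0\}$. Its integral is therefore $1+O(\omega^{-\beta})$. Normalizing gives a density $q=\sum_{i\le N_0}a_i\phi_{\sigma^2I}(\cdot-z_i)$ with $|z_i|\le2R_0$ and $a_i\ge\omega^{-C}$. It satisfies $q\le2f$ everywhere and $|q/f-1|\le C\omega^{-\beta}$ on $\{|x|\le R_0\}$. In particular $h(q,f)\le C\omega^{-\beta}$.

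\emph{Prior mass.} In the stick-breaking representation, let $\mathcal U$ be the event that $\|\sigma^2\Sigma^{-1}-I\|\le\omega^{-C_2}$ and, for all $i\le N_0$,
\[
|\theta_i-z_i|\le\omega^{-C_2},\qquad1-\omega^{-2\beta}\le w_i/a_i\le1-\omega^{-2\beta}/2 .
\]
The condition on $\Sigma$ has probability at least $\omega^{-C}e^{-C\omega^{\min(d,2)}}$. Each condition on an atom has probability at least $\omega^{-C}$. The density of $(w_1,\dots,w_{N_0})$ is at least $\alpha^{N_0}(1-\sum_{i\le N_0}w_i)^{\alpha-1}$, so the conditions on the weights have probability at least $\omega^{-CN_0}$. Hence $\Pi(\mathcal U)\ge\exp\{-C\omega^d(\log\omega)^{1+d/2}\}$.

Let $C_2$ be large. On $\mathcal U$ we have $\|p-q\|_1\le3\omega^{-2\beta}$, so $h(p,f)\le C\omega^{-\beta}$. Comparing the components one by one gives $p\ge q/2\ge f/4$ on $\{|x|\le R_0\}$. Outside this ball, $\log(f/p)\le C\omega^2|x|^2$. For $t\ge1/4$, both $t-1-\log t$ and $\log^2t$ are at most $C(\sqrt t-1)^2$. Apply this with $t=p/f$, and use \eqref{e:tail} on $\{p<f/4\}$. This shows that $p\in B(f,C\omega^{-\beta})$.
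\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:atoms}]
Write $q=\phi_\Sigma*G$, where $G$ has at most $k$ atoms. Define $\omega$ by $\omega^{-\beta}/A=2\delta$; it is large when $\delta$ is small.

\emph{The bandwidth is small.} Let $v$ be a unit eigenvector of $\Sigma$ with eigenvalue $s^2=\|\Sigma\|$. Then $q$ is the convolution of a probability measure with the $N(0,s^2)$ law along $v$. Let $\widehat u(\xi)=\widehat q(\xi)\chi_1(2\xi\cdot v/\omega)$, where $\chi_1$ is the one-dimensional cutoff. Then $u$ has spectrum in $\{|\xi\cdot v|\le\omega\}$, so NM2 gives $\|q-u\|_1\ge\delta$. On the other hand, $\|q-u\|_1$ is at most the $L_1(\R)$-norm of the inverse Fourier transform of
\[
a(t)=(1-\chi_1(t))e^{-s^2\omega^2t^2/8}.
\]
If $s\omega\ge1$, this norm is at most $C(\|a\|_2+\|a'\|_2)\le Ce^{-s^2\omega^2/16}$. Hence $\omega^2\|\Sigma\|\le C\log\omega$. We can therefore choose $\varpi=c\omega$ with $3\varpi^2\|\Sigma\|\le(\beta_0/2)\log\omega$.

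\emph{There are many atoms.} We count dimensions in the manner of Landau \cite{Lan}. The square integrable functions with spectrum in $\{|\xi|\le\varpi/2\}$ form a Hilbert space with reproducing kernel $K_x$, where $\|K_x\|_2^2=c_d\varpi^d$. Let $\varphi_1,\dots,\varphi_l$, $l\le k$, be an orthonormal basis of the span of the $K_\theta$, with $\theta$ ranging over the atoms of $G$. Put
\[
U=\frac1{c_d\varpi^d}\sum_{j\le l}|\varphi_j|^2 .
\]
By Bessel's inequality $0\le U\le1$, and $U=1$ at every atom. Also, $U$ has spectrum in $\{|\xi|\le\varpi\}$, and $\int U\le Ck\omega^{-d}$. With $\Lambda=\Lambda_{\Sigma,\varpi}$, \eqref{e:deconv} gives $1=\int U\,dG=\int(U+\Lambda*U)q$. Therefore, by \eqref{e:mod} and \eqref{e:Lambda},
\[
\int(1-U)f\le\delta(1+\|\Lambda\|_1)+\|\Lambda*f\|_1\le C\omega^{-\beta_0/2}.
\]
Since $f$ is bounded, $\int U\ge c$, and so $k\ge c\omega^d$.

If $f\ge\phi/A$, then $f\ge c\omega^{-\beta_0/4}$ on the ball $\{|x|^2\le(\beta_0/2)\log\omega\}$. The integral of $1-U$ over this ball is then at most $C\omega^{-\beta_0/4}$. Hence $\int U\ge c(\log\omega)^{d/2}$, and $k\ge c\omega^d(\log\omega)^{d/2}$.
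\end{proof}

\begin{thebibliography}{99}
\bibitem{Asc} F. Ascolani. Posterior concentration and adaptation of the mixing measure in Dirichlet process mixtures. arXiv:2606.29109, 2026.
\bibitem{BLRH} N. Bariletto, D. Le, A. Rinaldo, and N. Ho. Convergence rates for latent mixing measures in infinite homoscedastic location-scale mixture models. arXiv:2605.06845, 2026.
\bibitem{Bel} E. Belitser. On coverage and local radial rates of credible sets. {\em Ann. Statist.}, 45:1124--1151, 2017.
\bibitem{CD} A. Canale and P. De Blasi. Posterior asymptotics of nonparametric location-scale mixtures for multivariate density estimation. {\em Bernoulli}, 23:379--404, 2017.
\bibitem{Cas} I. Castillo. Lower bounds for posterior rates with Gaussian process priors. {\em Electron. J. Statist.}, 2:1281--1299, 2008.
\bibitem{Cox} D. D. Cox. An analysis of Bayesian inference for nonparametric regression. {\em Ann. Statist.}, 21:903--923, 1993.
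\bibitem{EW} M. D. Escobar and M. West. Bayesian density estimation and inference using mixtures. {\em J. Amer. Statist. Assoc.}, 90:577--588, 1995.
\bibitem{Fer} T. S. Ferguson. A Bayesian analysis of some nonparametric problems. {\em Ann. Statist.}, 1:209--230, 1973.
\bibitem{Fre} D. Freedman. On the Bernstein--von Mises theorem with infinite-dimensional parameters. {\em Ann. Statist.}, 27:1119--1141, 1999.
\bibitem{GGV} S. Ghosal, J. K. Ghosh, and A. W. van der Vaart. Convergence rates of posterior distributions. {\em Ann. Statist.}, 28:500--531, 2000.
\bibitem{GV07} S. Ghosal and A. W. van der Vaart. Posterior convergence rates of Dirichlet mixtures at smooth densities. {\em Ann. Statist.}, 35:697--723, 2007.
\bibitem{GV17} S. Ghosal and A. W. van der Vaart. {\em Fundamentals of Nonparametric Bayesian Inference}. Cambridge University Press, 2017.
\bibitem{GN} E. Gin\'e and R. Nickl. Confidence bands in density estimation. {\em Ann. Statist.}, 38:1122--1170, 2010.
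\bibitem{HS} A. Hadji and B. Szab\'o. Can we trust Bayesian uncertainty quantification from Gaussian process priors with squared exponential covariance kernel? {\em SIAM/ASA J. Uncertain. Quantif.}, 9:185--230, 2021.
\bibitem{KRV} W. Kruijer, J. Rousseau, and A. W. van der Vaart. Adaptive Bayesian density estimation with location-scale mixtures. {\em Electron. J. Statist.}, 4:1225--1257, 2010.
\bibitem{Lan} H. J. Landau. Necessary density conditions for sampling and interpolation of certain entire functions. {\em Acta Math.}, 117:37--52, 1967.
\bibitem{Lo} A. Y. Lo. On a class of Bayesian nonparametric estimates: I. Density estimates. {\em Ann. Statist.}, 12:351--357, 1984.
\bibitem{Low} M. G. Low. On nonparametric confidence intervals. {\em Ann. Statist.}, 25:2547--2554, 1997.
\bibitem{Ray} K. Ray. Adaptive Bernstein--von Mises theorems in Gaussian white noise. {\em Ann. Statist.}, 45:2511--2536, 2017.
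\bibitem{RV} J. Robins and A. W. van der Vaart. Adaptive nonparametric confidence sets. {\em Ann. Statist.}, 34:229--253, 2006.
\bibitem{RS} J. Rousseau and B. Szab\'o. Asymptotic frequentist coverage properties of Bayesian credible sets for sieve priors. {\em Ann. Statist.}, 48:2155--2179, 2020.
\bibitem{STG} W. Shen, S. T. Tokdar, and S. Ghosal. Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. {\em Biometrika}, 100:623--640, 2013.
\bibitem{SVZ} B. Szab\'o, A. W. van der Vaart, and J. H. van Zanten. Frequentist coverage of adaptive nonparametric Bayesian credible sets. {\em Ann. Statist.}, 43:1391--1428, 2015.
\bibitem{YP} Y. Yang and D. Pati. Bayesian model selection consistency and oracle inequality with intractable marginal likelihood. arXiv preprint, January 2017.
\end{thebibliography}
\end{document}
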